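\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\newtheorem{satz}{Theorem}[section]
\newtheorem{defin}[satz]{Definition}
\newtheorem{hl}[satz]{Proposition}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{ko}[satz]{Corollary}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Recurrent Geodesic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much does the stability of a geodesic flow say about its orbits? C.~Pries showed that on a compact surface equicontinuity of the geodesic flow forces all geodesics to be closed, and conjectured the same in higher dimensions. We prove this conjecture, and we show that much less than equicontinuity is needed:\\
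all geodesics of a compact Riemannian manifold $M$ are closed iff
$$\liminf_{T\to\infty}\ \sup_{\gamma}\ d(\gamma(0),\gamma(T))<\frac{\inj(M)}{60},$$
where $\gamma$ runs over the unit speed geodesics. So a geodesic flow is either periodic or stays a definite distance away from the identity for all large times. The proof uses the sheaf quantization of the flow and the symmetry given by reversing geodesics. We close with a remark on noncompact manifolds.
\end{abstract}

\section{Introduction}

Manifolds are smooth, connected, without boundary and of dimension $n\ge2$. Metrics are smooth and complete, and geodesics have unit speed. We write $\Phi$ for the geodesic flow on $SM$, $\gamma_v$ for the geodesic with initial vector $v$, $d$ for the distance and $\inj(M)$ for the injectivity radius. A \emph{P-manifold} is a Riemannian manifold all of whose geodesics are closed.

Pries \cite{Pr} proved that a compact surface is a P-manifold iff its geodesic flow is equicontinuous. He conjectured this for all dimensions, and he recorded Knieper's question whether strong recurrence of the flow forces the geodesics to close up. His argument rests on a return map and on a theorem of Kolev and P\'erou\`eme \cite{KP} about homeomorphisms of $S^2$, so it is tied to surfaces. There are characterizations of P-manifolds by lengths of closed geodesics and by minimax values \cite{CM,GGM}, but we know of no earlier proof of the conjecture in any dimension above two. Our main result, theorem \ref{main}, proves it in all dimensions, with equicontinuity weakened to a quantitative form of recurrence.

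Section 2 compares the recurrence conditions. In section 3 we use the sheaf kernels of Guillermou, Kashiwara and Schapira \cite{GKS} to attach an integer $m(T)$, a kind of Morse index, to each almost period $T$. Section 4 contains a topological result that passes from the fourth power of a symmetric kernel to its square. In section 5 this lets us divide the integers $m(T)$ by powers of two with control of a spectral norm, and an arithmetic argument then produces a true period. Section 6 deals with noncompact manifolds.

\section{Recurrence And Displacement}

\begin{defin}
A flow $\Phi$ on a metric space $X$ is equicontinuous if the family $(\Phi_t)_{t\in\mathbb R}$ is uniformly equicontinuous. It is recurrent if $\sup_{x}d(\Phi_{T_j}(x),x)\to0$ for some sequence $T_j\to\infty$.
\end{defin}

The following fact is classical.

\begin{lem}\label{AA}
An equicontinuous flow on a compact metric space is recurrent.
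\end{lem}

\begin{proof}
By Arzel\`a--Ascoli there are integers $n_j$ with $T_j=n_{j+1}-n_j\to\infty$ such that $\Phi_{n_j}$ converges uniformly. Then $\sup_x d(\Phi_{T_j}x,x)=\sup_xd(\Phi_{n_{j+1}}x,\Phi_{n_j}x)\to0$.
\end{proof}

\begin{defin}
The displacement of a geodesic flow at time $T$ is
$$\delta(T)=\sup_{v\in SM}d(\gamma_v(0),\gamma_v(T)).$$
\end{defin}

Clearly $\delta(-T)=\delta(T)$ and $\delta(T+T')\le\delta(T)+\delta(T')$. The next lemma reduces our problem to the simply connected case.

\begin{lem}\label{cover}
If $\delta(T)<\min\{T,\inj(M)\}$, then the universal cover $\tilde M$ is compact, and its displacement satisfies $\tilde\delta(2T)\le2\delta(T)$.
\end{lem}

\begin{proof}
Distinct points of a fibre of $\tilde M\to M$ are at least $2\inj(M)$ apart. So for $v\in S\tilde M$ there is exactly one deck transformation $a$ with $d(a\gamma_v(0),\gamma_v(T))\le\delta(T)$, and it is locally constant in $v$. Since $S\tilde M$ is connected, $a$ is independent of $v$. Reversing a geodesic gives $a=a^{-1}$. Hence
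$$d(\gamma_v(2T),\gamma_v(0))\le d(\gamma_v(2T),a\gamma_v(T))+d(a\gamma_v(T),a^2\gamma_v(0))\le2\delta(T)<2T.$$
No geodesic segment of length $2T$ in $\tilde M$ is minimal, so $\tilde M$ is compact.
\end{proof}

\section{The Kernels Of A Geodesic Flow}

In this section $M$ is compact and simply connected, and $r=\inj(M)/7$. We write $D(p,s)$ for the closed ball, $\Delta\subset M\times M$ for the diagonal and $N_s=\{(p,q)\mid d(p,q)\le s\}$.

\begin{defin}
A real number $T$ is an almost period if $\delta(T)<r/2$.
\end{defin}

The coefficient field is always $k=\mathbb F_2$. A \emph{sheaf} is an object of the bounded derived category of sheaves of $k$-vector spaces, and all functors are derived. A sheaf is \emph{locally constant} if its cohomology sheaves are. We use the following facts about the microsupport $\MS$, see \cite[\S5.4]{KS}.
\begin{itemize}
\item $F$ is locally constant on an open set iff $\MS(F)$ lies in the zero section there.
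\item $\MS(\mathcal Hom(F',F))$ lies in $\MS(F)$ where $F'$ is locally constant, and in $-\MS(F')$ where $F$ is locally constant.
\item (Morse lemma) If $F$ has compact support in $X$, $f$ is smooth and $df(x)\notin\MS(F)$ whenever $f(x)\ge a$, then $\RG(X,F)\to\RG(\{f<a\},F)$ is an isomorphism.
\end{itemize}

A \emph{kernel} is a sheaf $A$ on $M\times M$. Its transpose $A^\top$ is its pull-back under the exchange of the factors, and $A_p$ is its restriction to $\{p\}\times M$. Kernels are composed by $A\circ B=\pr_{13*}(\pr_{12}^{-1}A\otimes\pr_{23}^{-1}B)$, with neutral element $k_\Delta$. In the same way they act on sheaves on $M$ by $F\mapsto F\circ B$.

Call a kernel \emph{tame} if for every $(\xi,\eta)$ in its microsupport $\xi=0$ is equivalent to $\eta=0$. If $A$ or $B$ is tame, then every element of $\MS(A\circ B)$ has the form $(\xi,\zeta)$ with $(\xi,\eta)\in\MS(A)$ and $(-\eta,\zeta)\in\MS(B)$ for some $\eta$. The analogous estimate holds for $F\circ B$ with $B$ tame \cite[\S1.6]{GKS}. In particular, composing a tame kernel with a locally constant one, in either order, gives a locally constant kernel, and the two direct images of a tame kernel on $M$ are locally constant.

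\begin{satz}[Guillermou, Kashiwara, Schapira]\label{gks}
There are kernels $K_t$, $t\in\mathbb R$, such that:
\begin{enumerate}
\item $K_s\circ K_t\cong K_{s+t}$.
\item $K_t\cong k_{N_t}$ for $0\le t<\inj(M)$.
\item Every nonzero element of $\MS(K_t)$ is a positive multiple of $(v^\flat,-(\Phi_tv)^\flat)$ for some $v\in SM$.
\end{enumerate}
\end{satz}

\begin{proof}
Apply the existence and uniqueness theorem \cite[Theorem 3.7]{GKS} to the Hamiltonian $|\xi|$. See \cite[Examples 3.10, 3.11]{GKS} and \cite[\S4]{Zh} for 1, and for 2 with small $t$. The sheaf $k_{\{d(p,q)\le t\}}$ has the required microsupport for all $0<t<\inj(M)$, so 2 holds on this whole range by uniqueness.
\end{proof}

For $t\ge0$ the kernel $K_t$ is a power of some $k_{N_s}$. So it has no cohomology in negative degrees, and it is isomorphic to its transpose. Taking inverses we get
\begin{equation}\label{sym}
K_t^\top\cong K_t\qquad\text{for all }t\in\mathbb R.
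\end{equation}
This is the form in which we use the reversibility of the metric. By 3, $K_t$ is tame, and it is locally constant outside $N_{\delta(t)}$.

Let $F$ be a sheaf on $M$ which is locally constant outside $D(p,\delta)$, where $\delta<r$. Choose a closed metric ball $D$ of radius less than $\inj(M)$ containing $D(p,\delta)$ in its interior, and a point $q\in D-D(p,\delta)$. Put
$$V_p(F)=\text{fibre of }\ \RG(D,F)\to F_q .$$
Up to isomorphism this does not depend on $q$, because $D-D(p,\delta)$ is connected. It does not depend on $D$, because the region between two nested smooth discs is a collar. The complex $V_p(F)$ vanishes for locally constant $F$, so a morphism with locally constant cone does not change it.

\begin{hl}\label{index}
For every almost period $T$ there is an integer $m(T)$ with $V_p((K_T)_p)\cong k[-m(T)]$ for all $p$. If $T$, $T'$ and $T-T'$ are almost periods, then $m(T-T')=m(T)-m(T')$.
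\end{hl}

For related results on sheaves and $C^0$ limits of contactomorphisms see \cite{AIKL}.

\begin{proof}
Fix $p$. Let $\rho=d(p,\cdot)$, $S=\{\rho=3r\}$ and $\delta=\delta(T)$. For $a<b$ in $\{r,2r,4r,5r\}$ put
$$E^T_{a,b}=k_{\{a<\rho\le b\}}\circ K_T .$$
The nonzero elements of $\MS(E^T_{a,b})$ are positive multiples of $-(\Phi_T\nabla\rho(x))^\flat$ with $\rho(x)\in\{a,b\}$. So $E^T_{a,b}$ is locally constant where $|\rho-a|>\delta$ and $|\rho-b|>\delta$.

By (\ref{sym}), the stalk of $E^T_{a,b}$ at $q$ is the fibre of $\RG(D(p,b),(K_T)_q)\to\RG(D(p,a),(K_T)_q)$. It vanishes if $\rho(q)\notin[a-\delta,b+\delta]$, and it is $V_q((K_T)_q)$ if $a+\delta<\rho(q)<b-\delta$. Varying $p$, we see that the isomorphism class of $V_q((K_T)_q)$ is locally constant in $q$, hence constant. We also see that the natural morphism $E^T_{2r,5r}\to E^T_{r,4r}$ is an isomorphism near $S$. Let $\cV_T$ be the common restriction of these sheaves to $S$. It is locally constant with stalk $V_q((K_T)_q)$, and $\cV_0=k_S$.

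We claim that $\MS(E^T_{a,b})$ contains no covector $d\rho(x')$. Otherwise there is a geodesic $\gamma$ with $\dot\gamma(0)=\nabla\rho(x)$, $\rho(x)\in\{a,b\}$ and $\dot\gamma(T)=-\nabla\rho(x')$. Then $\rho(\gamma(-r))=\rho(x)-r$ and $\rho(\gamma(T-r))=\rho(x')+r\ge\rho(x)-\delta+r$. This gives $\delta\ge2r-\delta$, which is false.

Let $T'$ be a second almost period and $H=\mathcal Hom(E^{T'}_{2r,5r},E^T_{r,4r})$. Its support is a compact subset of $\{3r/2<\rho<9r/2\}$. In this shell the first argument is locally constant for $\rho\ge3r$, and the second for $\rho\le3r$. By the claim, the differential of $(\rho-3r)^2$ misses $\MS(H)$ away from $S$. The Morse lemma reduces $\RG(M,H)$ to a thin collar of $S$, so
\begin{equation}\label{hom}
\RHom(E^{T'}_{2r,5r},E^T_{r,4r})\cong\RHom(\cV_{T'},\cV_T).
\end{equation}
The left side depends only on $T-T'$, since $K_{T'}$ is invertible. In particular $\RHom(\cV_T,\cV_T)\cong\RG(S,k)$.

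If $n\ge3$, the cohomology sheaves of $\cV_T$ are constant. A nonzero map from the highest to the lowest one would give a nonzero endomorphism of negative degree, unless there is only one. If $n=2$, then $\cV_T$ is the direct sum of its shifted cohomology sheaves, since $\operatorname{Ext}^j$ vanishes for $j\ge2$ between local systems on a circle. As $\Hom(\cV_T,\cV_T)=k$, there is again only one, and its monodromy is the identity. In both cases $\cV_T$ is a shifted constant sheaf with endomorphism ring $k$, that is $\cV_T\cong k_S[-m(T)]$. The last assertion follows by comparing (\ref{hom}) for the pairs $(T',T)$ and $(0,T-T')$.
\end{proof}

The next lemma is a degree count in the spirit of the Bott--Samelson theorem \cite[Chapter 7]{Be}.

\begin{lem}\label{support}
Let $F$ be locally constant outside $D(p,\delta)$, $\delta<r$, with $\RG(M,F)\cong k$ and $V_p(F)\cong k[-m]$.
\begin{enumerate}
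\item If $m=0$, then $F$ vanishes outside $D(p,\delta)$.
\item Let $m\ne0$, and suppose that $F$ has no cohomology in negative degrees. Put $C=\RG(D(p,r),F)$. Then $\tau_{\ge m}C\cong k[-m]$, and $\tau_{<m}C\to F_q$ is an isomorphism for $\delta<d(p,q)\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $C$ and $q$ as in 2. Let $U=M-D(p,r)$ and $W=\RG_c(U,F)$. There are distinguished triangles
$$W\to k\to C,\qquad k[-m]\to C\to F_q .$$
If $F_q=0$, then $F$ vanishes outside $D(p,\delta)$, so $C\cong k$ and $m=0$. Suppose that $F_q\neq0$, and let $a\le b$ be its lowest and highest degrees. The set $U$ is simply connected, and $H_c^*(U)$ is the reduced cohomology of $M$. Hence $W$ has cohomology only in degrees $a+2,\dots,b+n$, and $H^{b+n}(W)\ne0$. By the first triangle, $b+n=0$ or $H^{b+n-1}(C)\ne0$. In the latter case the second triangle gives $b+n-1=m$.

If $m=0$, we get $a\le b\le-1$ in either case. The first triangle gives $H^a(C)=0$. The second then gives $a=b=-1$ and $C=0$. So $W\cong k$ and $b+n=0$, which contradicts $n\ge2$. This proves 1.

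In the situation of 2 we have $b\ge0$. So $b=m-n+1<m$ and $H^m(C)\ne0$. Therefore $k\to H^m(C)$ is an isomorphism, and both assertions follow from the second triangle.
\end{proof}

Write $A\sim B$ if the kernels $A$ and $B$ are joined by a finite chain of morphisms, in either direction, with locally constant cones. Then $\MS(A)$ and $\MS(B)$ agree outside the zero section.

\begin{defin}
A kernel $B$ is normalized if $\pr_{1*}B\cong k_M\cong\pr_{2*}B$. The nonzero element $\beta$ of $H^0(M\times M,B)=k$ is then called its unit. A morphism of normalized kernels is unital if it maps unit to unit. A kernel has type $(t,m)$ if it is normalized and $B\sim K_t[m]$.
\end{defin}

By the projection formula, a composition of normalized kernels is normalized, and its unit is the product of the units. So $\circ$ and $\top$ preserve unital morphisms. Kernels of type $(t,m)$ are tame, and hence types add under composition. By (\ref{sym}), transposition preserves the type.

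For a tame kernel it is enough to check $\pr_{1*}B\cong k_M$. Indeed, $\pr_{2*}B$ then has constant cohomology sheaves and total cohomology $H^*(M)$, and a look at the lowest and highest degrees shows that it is $k_M$. For example, $K_t$ has type $(t,0)$: this is clear for small $t\ge0$, and follows for all $t$ from the group law.

Let $\cD\subset\mathbb Z$ be the subgroup generated by the integers $m(T)$, where $T$ runs over the almost periods.

\begin{hl}\label{kernels}
For $t\in\mathbb R$ and $m\in\cD$ there is a kernel $B_{t,m}$ of type $(t,m)$, unique up to isomorphism. Moreover:
\begin{enumerate}
\item $B_{t,m}\circ B_{t',m'}\cong B_{t+t',m+m'}$, $\ B_{t,m}^\top\cong B_{t,m}$ and $B_{t,0}\cong K_t$.
\item For $0\le\epsilon\le r$ there is exactly one unital morphism $B_{t+\epsilon,m}\to B_{t,m}$. We call it canonical.
\item If $T$ is an almost period, then $B_{T,m(T)}$ is supported in $N_{\delta(T)}$.
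\end{enumerate}
\end{hl}

\begin{proof}
Let $T>0$ be an almost period and $m=m(T)$. We construct a kernel of type $(T,m)$. If $m=0$, take $K_T$. Otherwise let $\pr:N_r\to M$ be the first projection and put
$$\mathcal C=\pr_*(K_T|_{N_r})\cong(K_T\circ K_r)|_\Delta\cong K_{T+r}|_\Delta .$$
The endpoints of a geodesic of length $T+r$ are at least $r-\delta(T)$ apart, so $\mathcal C$ is locally constant. By lemma \ref{support}, $\tau_{\ge m}\mathcal C\cong k_M[-m]$, and the natural morphism $\pr^{-1}\tau_{<m}\mathcal C\to K_T|_{N_r}$ is an isomorphism outside $N_{\delta(T)}$. Let $Q$ be its cone, extended by zero to $M\times M$. The fibre of $K_T\to Q$ is $\pr^{-1}\tau_{<m}\mathcal C$ in the interior of $N_r$ and $K_T$ outside $N_{\delta(T)}$. So it is locally constant. Since $\pr_{1*}Q\cong\tau_{\ge m}\mathcal C$, the kernel $Q[m]$ has type $(T,m)$.

Composing with $K_{-T}$ gives a kernel of type $(0,m)$. If $B$ has type $(0,m)$ and $\mathbb D$ is Verdier duality, then $(\mathbb DB)[-n]$ has type $(0,-m)$. Indeed, $\mathbb D$ preserves locally constant sheaves, commutes with $\pr_{1*}$, and sends $k_\Delta$ and $k_M$ to their shifts by $n$. Composition now gives all types $(t,m)$ with $m\in\cD$.

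If $B$ has type $(T,m(T))$, then $V_p(B_p)\cong k$ for all $p$, so lemma \ref{support} gives 3. In particular, a kernel of type $(0,0)$ is supported on $\Delta$, and being normalized it is $k_\Delta$. So every kernel of type $(t,m)$ is a two-sided inverse of every kernel of type $(-t,-m)$. This gives uniqueness, and with it 1.

Since $B_{t,m}$ is invertible, $\Hom(B_{t+\epsilon,m},B_{t,m})=\Hom(k_{N_\epsilon},k_\Delta)=k$. The nonzero element is induced by the restriction $k_{N_\epsilon}\to k_\Delta$, which is unital.
\end{proof}

\section{Square Roots Of Kernels}

This section is purely topological, and $M$ may be any compact $n$-manifold. Let $\omega\in H^n(M)$ be the generator. For a normalized kernel $A$ with unit $\beta$ put
$$h(A)=H^*(\Delta,A|_\Delta),\qquad \iota_A:H^*(M)\to h(A),\quad\iota_A(a)=a\cdot\beta|_\Delta .$$
Unital morphisms commute with the maps $\iota$.

\begin{lem}\label{dual}
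The following are equivalent: there is a unital morphism $A\to k_\Delta$; the map $\iota_A$ is injective; $\iota_A(\omega)\ne0$.
\end{lem}

\begin{proof}
A unital morphism $A\to k_\Delta$ induces a left inverse of $\iota_A$. By Verdier duality, $\Hom(A,k_\Delta[n-j])$ is the dual space of $h^j(A)$. So if $\iota_A(\omega)\neq0$, there is $u:A\to k_\Delta$ with $\omega\cdot u(\beta)\ne0$, and $u$ is unital.
\end{proof}

\begin{defin}
A unital morphism $A\to A'$ is clean if $\iota_{A'}$ is injective and has the same image as $h(A)\to h(A')$.
\end{defin}

\begin{hl}\label{root}
Let $B_0\to B_1\to\dots\to B_{6n+2}$ be unital morphisms of normalized kernels, and let $A_i=B_i\circ B_i^\top$. If all the induced morphisms $A_i\circ A_i\to A_{i+1}\circ A_{i+1}$ are clean, then $A_0\to A_{2n+1}$ is clean.
\end{hl}

The proof uses an action of the Klein four-group. When $B_i=K_t$, it corresponds to the action on loops by reversal and half rotation. This action was recently used to find infinitely many closed geodesics \cite{OA,CDZ}, and equivariant Morse theory of loops underlies the work on Berger's conjecture \cite{RW,Di}. Lemma \ref{die} below is modelled on the use of power operations in Floer theory by Seidel \cite{Se} and Shelukhin \cite{Sh}. No result of these papers is used.

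We recall three standard tools. Let a finite group $G$ act on $X$, and let $F$ be a complex of $G$-equivariant sheaves. Then $\RG(X,F)$ is a complex of $k[G]$-modules, and $H^j_G(X,F)=\Hom_G(k,F[j])$ is its hypercohomology.

\emph{The Gysin sequence.} If $z\in H^1(G)$ is a nonzero character with kernel $G'$, then for every complex $Y$ of $k[G]$-modules there is an $H^*(G)$-linear exact sequence
$$\cdots\to H_G^{j-1}(Y)\xrightarrow{\ z\ }H^j_G(Y)\to H^j_{G'}(Y)\to H_G^j(Y)\xrightarrow{\ z\ }\cdots$$

\emph{Squares.} Let $X\to Z$ be a $G$-map. The square $F\boxtimes F$ on $X\times_ZX$ is equivariant for $G\times\mathbb Z/2$, where $\mathbb Z/2$ exchanges the factors. This construction preserves quasi-isomorphisms, so it is a (nonadditive) functor of derived categories. Applied to morphisms $k\to F[j]$ it gives
$$P:H_G^j(X,F)\to H^{2j}_{G\times\mathbb Z/2}(X\times_ZX,F\boxtimes F).$$
The operation $P$ is natural and multiplicative, and $P(0)=0$. For $F=k$ and $X=Z$ it is the total Steenrod square $\Sq_z(a)=\sum_i\Sq^i(a)z^{j-i}$, where $z$ is the character of $\mathbb Z/2$, see \cite{Ep}. For $X=M$, $Z$ a point and $G$ trivial, $\Pi:=P(\omega)$ is the equivariant Thom class of a point of $\Delta$ in $M\times M$.

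\emph{The Gysin map of the diagonal.} The Thom class of $\Delta$ is a morphism $k_\Delta\to k_{M\times M}[n]$, equivariant for the exchange of the factors. Tensoring it with $F$ gives a map $i_!$ of degree $n$ from the equivariant cohomology of $F$ on $\Delta$ to that on $M\times M$. It is natural in $F$ and linear over the cohomology of the group. For $F=k$ we have $i_!(\omega)=\Pi$. Followed by restriction to $\Delta$, the map $i_!$ is multiplication by the equivariant Euler class of the normal bundle. All this also applies to $\Delta\times M^2\subset M^4$.

\begin{lem}\label{tower}
Let $Y_0\to\dots\to Y_\ell$ be morphisms in the derived category of $k[G]$-modules, where each $Y_i$ has cohomology only in degrees $0,\dots,\ell-1$. Let $H\subset H^*(Y_0)$ be a graded subspace which injects into each $H^*(Y_{i+1})$ and has the same image there as $H^*(Y_i)$. Then there is a morphism $Y_0\to Y'$ which maps $H$ isomorphically onto $H^*(Y')$.
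\end{lem}

\begin{proof}
Suppose that $H\to H^*(Y_i)$ is bijective in degrees below $j$ for all $i$. This is true for $j=0$. The fibre of $Y_i\to Y_{i+1}$ then has no cohomology below degree $j$. In degree $j$ its cohomology is the kernel $L_i$ of $H^j(Y_i)\to H^j(Y_{i+1})$, which is a complement of the image of $H^j$. Truncating the fibre gives a morphism $L_i[-j]\to Y_i$. Its cone $Y_i'$ has cohomology $H^*(Y_i)/L_i$, and $Y_i\to Y_{i+1}$ factors through $Y'_i$.

The composites $Y_i'\to Y_{i+1}\to Y'_{i+1}$ form a chain with one morphism fewer. It satisfies the same conditions on $H$, and now $H\to H^*(Y_i')$ is bijective in degrees below $j+1$. After $\ell$ such steps we are done.
\end{proof}

\begin{lem}\label{klein}
Let $B_0\to\dots\to B_{4n+1}$ be unital morphisms and $A_i=B_i\circ B_i^\top$. If all $A_i\circ A_i\to A_{i+1}\circ A_{i+1}$ are clean, then $\iota_{A_0}(\omega)\ne0$.
\end{lem}

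\begin{proof}
Give $M^4$ the coordinates $(x,x',q,q')$, and indicate pull-backs by writing the coordinates as arguments. Let $\sigma$ exchange $x$ and $x'$, let $\tau$ exchange $q$ and $q'$, and let $G=\langle\sigma,\tau\rangle$. Then $H^*(G)=k[y,z]$, where $(y,z)$ is the basis dual to $(\sigma,\tau)$. Put $w=y+z$. Define
$$\mathbf A_i=B_i(x,q)\otimes B_i(x',q),\qquad \mathbf B_i=\mathbf A_i(x,x',q)\otimes\mathbf A_i(x,x',q').$$
Thus $\mathbf A_i$ is the square of $B_i$ over the coordinate $q$ and is $\sigma$-equivariant, while $\mathbf B_i$ is the square of $\mathbf A_i$ over $(x,x')$ and is $G$-equivariant. The complex $Y_i=\RG(M^4,\mathbf B_i)$ of $k[G]$-modules has cohomology $h(A_i\circ A_i)$. Let $\beta$ be the unit of $B_0$, and put $\alpha=P(\beta)$ and $b=P(\alpha)\in H_G^0(Y_0)$. Then $\iota_{A_0\circ A_0}(a)=a(x)b$. We study the classes
$$\Omega=\Pi(x,x')\,b,\qquad\Omega'=\Pi(q,q')\,b\qquad\text{in }H_G^{2n}(Y_0).$$

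\emph{Step 1: three identities.} Since $B_0$ is normalized, there is a graded linear automorphism $\theta$ of $H^*(M)$ with $a(x)\beta=(\theta a)(q)\beta$. Necessarily $\theta\omega=\omega$. Squaring gives, for homogeneous $a$,
\begin{equation}\label{e0}
P(a)(x,x')\,\alpha=\Sq_y(\theta a)(q)\,\alpha\qquad\text{in }H^*_\sigma(M^3,\mathbf A_0).
\end{equation}
Multiplying by $\alpha(x,x',q')$ we obtain
\begin{equation}\label{e1}
\big(P(a)(x,x')\,b\big)\big|_\sigma=\Sq_y(\theta a)(q)\,b\qquad\text{in }H^*_\sigma(Y_0).
\end{equation}
In particular $\Omega|_\sigma=y^n\omega(q)b$.

For $a=\omega$, equation (\ref{e0}) reads $\Pi(x,x')\alpha=y^n\omega(q)\alpha$. We square it once more. We have $\Sq_z(y)=yw$. We also have $\Sq_z(\Pi)=z^nw^n\Pi$ by Thom's formula, because the tangent space of $M\times M$ at a point of $\Delta$ is the sum of $n$ trivial and $n$ sign representations of $\sigma$. Hence
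\begin{equation}\label{e2}
z^nw^n\,\Omega=y^nw^n\,\Omega'.
\end{equation}

Now assume that $\iota_{A_0}(\omega)=0$. This says that the $\sigma$-equivariant class $\omega(x)\alpha$ on $\{x=x'\}\subset M^3$ vanishes nonequivariantly. By the Gysin sequence it equals $y\zeta$ for some $\zeta$. Squaring gives $z^n\omega(x)b=ywP(\zeta)$ on $\{x=x'\}\subset M^4$. Applying $i_!$ we get
\begin{equation}\label{e3}
z^n\,\Omega=yw\cdot i_!P(\zeta).
\end{equation}

\emph{Step 2: passage to a free module.} Apply lemma \ref{tower} to the truncations of the $Y_i$ to the degrees $0,\dots,4n$, with $H$ the image of $\iota_{A_0\circ A_0}$. We obtain a complex $Y'$. Truncation from above at $4n$ does not change equivariant cohomology in degrees $\le4n$. So in these degrees there are maps
$$H_G^*(Y_0)\to E:=H^*_G(Y'),\qquad H^*_\sigma(Y_0)\to E_\sigma:=H^*_\sigma(Y'),$$
compatible with restriction and with multiplication by $y$ and $z$. We keep our names for the images of classes. The identities (\ref{e1}), (\ref{e2}), (\ref{e3}) have degree at most $4n$, so they remain true.

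As $a$ runs through a homogeneous basis of $H^*(M)$, the $\sigma$-equivariant classes $a(q)b$ restrict to a basis of $H^*(Y')$. So they form a basis of $E_\sigma$ over $k[y]$. The classes in (\ref{e1}) are independent over $k[y]$, since $\Sq_y(a)$ is $y^{\deg a}a$ plus terms of higher degree in $H^*(M)$. Hence the cokernel of $E\to E_\sigma$ is killed by a power of $y$. By the Gysin sequence, so is the kernel of $z$ on $E$.

Let $J\subset E$ consist of the elements killed by some power of $z$. By induction on this power, each element of $J$ is killed by a power of $y$. It therefore restricts to zero in the free module $E_\sigma$, and so it is divisible by $z$. Thus $J=zJ$. Since $J$ is graded and bounded below, $J=0$. So $z$ is injective on $E$, and $E/zE=E_\sigma$ is free over $k[y]$. It follows that $E$ is free over $k[y,z]$.

\emph{Step 3: the contradiction.} In the free module $E$, equation (\ref{e2}) shows that $y^n$ divides $\Omega$, and (\ref{e3}) shows that $w$ divides $\Omega$. So $\Omega\in y^nwE$. Restriction to $\sigma$ sends $w$ to $y$, and we get $y^n\omega(q)b\in y^{n+1}E_\sigma$. This is impossible, since $\omega(q)b$ belongs to a basis of $E_\sigma$.
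\end{proof}

\begin{lem}\label{die}
Let $A_0\to\dots\to A_{2n+1}\to k_\Delta$ be unital morphisms. If $A_i\circ A_i\to A_{i+1}\circ A_{i+1}$ is clean for $0\le i\le 2n$, then $A_0\to A_{2n+1}$ is clean.
\end{lem}

\begin{proof}
Each $h(A_i)$ is the direct sum of $\iota(H^*(M))\cong H^*(M)$ and the kernel of $h(A_i)\to h(k_\Delta)$. Let $\zeta\in h^j(A_0)$ lie in this kernel. We have to show that its image $\zeta'\in h^j(A_{2n+1})$ vanishes.

The sheaf $A_i\otimes A_i^\top$ is equivariant for the exchange of the factors of $M\times M$, and on $\Delta$ it is the square of $A_i|_\Delta$. Let $z$ be the character of this group $\mathbb Z/2$. The complex $X_i=\RG(M\times M,A_i\otimes A_i^\top)$ has cohomology $h(A_i\circ A_i)$. Let $F_i$ be the fibre of the equivariant morphism $X_i\to\RG(\Delta,k)$, and choose morphisms $F_i\to F_{i+1}$ compatible with $X_i\to X_{i+1}$.

The space $H^*(F_i)$ is the kernel of $h(A_i\circ A_i)\to H^*(M)$. By cleanness, $H^*(F_i)\to H^*(F_{i+1})$ is zero. By the Gysin sequence, $H^*_{\mathbb Z/2}(F_i)$ is then mapped into $zH^*_{\mathbb Z/2}(F_{i+1})$. The class $i_!P(\zeta)\in H^*_{\mathbb Z/2}(X_0)$ maps to $i_!P(0)=0$ in $H^*_{\mathbb Z/2}(\Delta,k)$, so it comes from $F_0$. Hence its image $i_!P(\zeta')\in H^*_{\mathbb Z/2}(X_{2n+1})$ is divisible by $z^{2n+1}$.

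If $\zeta'\ne0$, Verdier duality gives $\xi:A_{2n+1}\to k_\Delta[n-j]$ with $\xi(\zeta')=\omega$. The equivariant morphism $\xi\otimes\xi^\top$ sends $i_!P(\zeta')$ to the product of $\Sq_z(\omega)=z^n\omega$ with the Euler class $z^n+w_1(M)z^{n-1}+\cdots$. This product is $z^{2n}\omega$, which is not divisible by $z^{2n+1}$ in $H^*(M)[z]$. So $\zeta'=0$.
\end{proof}

\begin{proof}[Proof of proposition \ref{root}]
Lemma \ref{klein}, applied to $B_{2n+1}\to\dots\to B_{6n+2}$, and lemma \ref{dual} give a unital morphism $A_{2n+1}\to k_\Delta$. Now apply lemma \ref{die}.
\end{proof}

\section{Recurrent Geodesic Flows In All Dimensions}

For the easy direction of our theorem we quote a classical result.

\begin{satz}[Wadsley]\label{wad}
The geodesic flow of a compact P-manifold is periodic.
\end{satz}

\begin{proof}
See \cite{Wa} or \cite[Appendix A]{Be}.
\end{proof}

\begin{satz}\label{main}
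For a compact Riemannian manifold $M$ of dimension $n\ge2$ the following conditions are equivalent:
\begin{enumerate}
\item $M$ is a P-manifold.
\item The geodesic flow is equicontinuous.
\item The geodesic flow is recurrent.
\item $\liminf_{T\to\infty}\delta(T)<\inj(M)/60$.
\end{enumerate}
\end{satz}

A periodic flow on a compact space is equicontinuous, so 1 implies 2 by theorem \ref{wad}. Lemma \ref{AA} shows that 2 implies 3, and 3 clearly implies 4.

Assume 4. By lemma \ref{cover} the universal cover is compact. Its injectivity radius is at least that of $M$, and it suffices to show that its geodesic flow is periodic. So we replace $M$ by this cover and use the notation of section 3. Since $2\cdot7/60<1/4$, lemma \ref{cover} gives a sequence
\begin{equation}\label{seq}
T_j\to\infty\qquad\text{with}\qquad\delta(T_j)<r/4 .
\end{equation}
For $m\in\cD$ define
$$c(m)=\inf\{t\mid\text{there is a unital morphism }B_{t,m}\to k_\Delta\},\qquad\|m\|=c(m)+c(-m).$$
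These are analogues of Viterbo's spectral invariant and spectral norm \cite{Vi}.

\begin{lem}\label{norm}
The following holds:
\begin{enumerate}
\item If $T$ is an almost period and $\delta(T)\le s\le r$, then $\iota$ is bijective for $B_{T+s,m(T)}$.
\item A unital morphism $B_{t,m}\to k_\Delta$ exists iff $t\ge c(m)$.
\item The function $c$ is finite and subadditive, and $c(0)=0$. So $\|\cdot\|$ is nonnegative, even and subadditive.
\item $|c(m(T))-T|\le\delta(T)$ for every almost period $T$.
\item If $\|m\|=0$, then $\Phi_{c(m)}$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
For a normalized kernel $B$ and $0\le s\le r$ we have
\begin{equation}\label{tube}
h(B\circ K_s)=H^*(N_s,B),
\end{equation}
and $\iota$ becomes the restriction $H^*(M)\cong H^*(M\times M,B)\to H^*(N_s,B)$. Since $B_{T,m(T)}$ is supported in $N_{\delta(T)}$, this gives 1.

The canonical morphisms show that the set in the definition of $c(m)$ contains, with each element, all larger numbers. If $t$ is not in this set, then $\iota(\omega)=0$ for $B_{t,m}$ by lemma \ref{dual}. A class which vanishes on $\Delta$ vanishes on some $N_s$ with $s>0$. By (\ref{tube}), $t+s$ is then not in the set either. This proves 2.

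Composition of kernels shows that the sum of the sets for $m$ and $m'$ lies in the set for $m+m'$. A unital morphism $K_{-\epsilon}\to k_\Delta$ with $0<\epsilon\le r$ would give a nonzero morphism $k_\Delta\to k_{N_\epsilon}$, and there is none. So $c(0)=0$. By 1 we have $c(\pm m(T))\le\pm T+\delta(T)$. Hence $c<\infty$ on $\cD$, and $c(m)+c(-m)\ge0$. This gives 3 and 4.

Finally let $t=c(m)=-c(-m)$. There are unital morphisms $B_{t,m}\to k_\Delta$ and $B_{-t,-m}\to k_\Delta$. Composing the second with the kernel $B_{t,m}$ gives a unital morphism $k_\Delta\to B_{t,m}$. By proposition \ref{kernels}, unital endomorphisms are identities, so $B_{t,m}\cong k_\Delta$. Hence $(v^\flat,-v^\flat)\in\MS(K_t)$ for all $v\in SM$, which means $\Phi_tv=v$.
\end{proof}

\begin{lem}\label{divide}
Let $T$ be an almost period and $i\ge0$. Let $e_j\in\cD$ be a sequence with $\|e_j\|\to0$ and $m(T)+e_j\in2^{i+1}\cD$. Then
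$$\limsup_{j\to\infty}\Big\|\frac{m(T)+e_j}{2^i}\Big\|\le\frac{2r}{2^i}.$$
\end{lem}

\begin{proof}
Let $I$ be an open interval of length at most $r$. Call a sequence $(t_j,m_j)$ in $\mathbb R\times\cD$ \emph{clean on $I$} if, for any $s<s'$ in $I$, the canonical morphism $B_{t_j+s',m_j}\to B_{t_j+s,m_j}$ is clean for all large $j$.

Suppose that $(t_j,m_j)$ is clean on $I$ and that $m_j\in4\cD$. We claim that $(t_j/2,m_j/2)$ is clean on $I/2$. Given $s<s'$ in $I/2$, choose $s_0>s_1>\dots>s_{6n+2}$ in $I/2$ with $s_0=s'$ and $s_{2n+1}=s$. Join the kernels $B_\ell=B_{t_j/4+s_\ell/2,\,m_j/4}$ by the canonical morphisms. By proposition \ref{kernels},
$$A_\ell=B_\ell\circ B_\ell^\top\cong B_{t_j/2+s_\ell,\,m_j/2},\qquad A_\ell\circ A_\ell\cong B_{t_j+2s_\ell,\,m_j}.$$
The induced morphisms are unital, hence canonical. For large $j$ proposition \ref{root} applies, and it proves the claim.

Now put $m=m(T)$, $m_j=m+e_j$ and $t_j=T+c(e_j)$. This sequence is clean on $I=(r/2,r)$. Indeed, let $s<s'$ in $I$, and let $j$ be so large that $\|e_j\|\le s'-s$. Then $B_{c(e_j),e_j}$ and $B_{s'-s-c(e_j),-e_j}$ admit unital morphisms to $k_\Delta$. These induce unital morphisms
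$$B_{t_j+s',m_j}\to B_{T+s',m}\to B_{t_j+s,m_j}\to B_{T+s,m}.$$
For the second and the fourth kernel $\iota$ is bijective. So the composite of the first two morphisms, which is the canonical one, is clean.

Applying the claim $i$ times, we find that $(t_j/2^i,m_j/2^i)$ is clean on $I/2^i$. The target of a clean morphism admits a unital morphism to $k_\Delta$. So for large $j$
$$c(m_j/2^i)\le(T+c(e_j)+r)/2^i .$$
The same argument for $-T$ and $-e_j$ gives $c(-m_j/2^i)\le(-T+c(-e_j)+r)/2^i$. Add the two inequalities.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
By lemma \ref{norm}, $|m(T)|\to\infty$ when $T\to\infty$ through almost periods. In particular $\cD=\nu\mathbb Z$ with $\nu>0$. The differences of the numbers $T_j$ in (\ref{seq}) are almost periods. For each $i$, infinitely many $m(T_j)$ are congruent modulo $2^i\nu$. So by proposition \ref{index} there are, for each $i$, arbitrarily large almost periods $T$ with $0\ne m(T)\in2^i\cD$.

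Choose almost periods $S_j$ with $0\ne m(S_j)\in2^{j+1}\cD$. Write $m(S_j)=2^{v_j}e_j$, where $v_j\ge j$ and $e_j$ is an \emph{odd} multiple of $2\nu$. Lemma \ref{divide}, applied to $S_j$ and the zero sequence, gives
$$\|e_j\|\le2r/2^{v_j}\longrightarrow0 .$$

Let $T$ and $T'$ be almost periods with $|T|>r$, $m(T)=2\nu l$ and $m(T')=2\nu l'$, where $l,l'$ are nonzero integers. Changing the signs of $T$ and $T'$ if necessary, we assume $l,l'>0$. Fix $i$. Since $e_j/(2\nu)$ is odd, there are integers $0\le b_j,b_j'<2^i$ and $x_j,x_j'\in2\nu\mathbb Z$ with
$$m(T)+b_je_j=2^ix_j,\qquad m(T')+b_j'e_j=2^ix_j'.$$
The norms of $b_je_j$ and $b_j'e_j$ tend to zero. By lemma \ref{divide}, $\limsup\|x_j\|$ and $\limsup\|x_j'\|$ are at most $2r/2^i$.

Write $2^i=al'+a'$ with integers $a\ge0$ and $0\le a'<l'$. Using $l\,m(T')=l'm(T)$ we compute
$$2^i\big(al\,x_j'+a'x_j-m(T)\big)=(al\,b_j'+a'b_j)\,e_j .$$
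The left side is divisible by $2^i\cdot2\nu$, and $e_j/(2\nu)$ is odd. So $f_j=(al\,b_j'+a'b_j)/2^i$ is an integer, and it is bounded independently of $j$. We have
$$m(T)=al\,x_j'+a'x_j-f_je_j .$$
Taking norms and letting $j\to\infty$ gives
$$\|m(T)\|\le(al+a')\frac{2r}{2^i}\le2r\Big(\frac l{l'}+\frac{l'}{2^i}\Big).$$
Let first $i\to\infty$, and then choose $T'$ with $l'$ arbitrarily large. We conclude that $\|m(T)\|=0$. By lemma \ref{norm}, $\Phi_{c(m(T))}$ is the identity, and $c(m(T))\ne0$ because $|T|>r$. So the geodesic flow is periodic.
\end{proof}

The hypotheses cannot be relaxed in the following three directions.

First, reversibility is essential. Let $X$ be the Killing field of a $2\pi$-periodic rotation of the round sphere. Katok's Finsler metric \cite{Ka,Zi} has the Hamiltonian $|\xi|+\epsilon\,\xi(X)$, with $\epsilon$ small. Its geodesic flow is part of an action of a $2$-torus, so it is equicontinuous, but for irrational $\epsilon$ it has orbits that are not closed. Here (\ref{sym}) fails.

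Second, finitely many times $T$ are not enough in condition 4. For an ellipsoid close to the unit sphere, $\delta$ is as small as we like at any given finite set of multiples of $2\pi$.

Third, equicontinuity cannot be replaced by distality, as the flat torus shows \cite{Pr}.

We have not tried to optimize the constant $60$.

\section{Noncompact Manifolds}

If $M$ is not assumed to be compact, equicontinuity and recurrence depend on the metric on $SM$. Following \cite{Pr} we take the Sasaki metric, for which the projection $SM\to M$ does not increase distances.

\begin{ko}
Let $M$ be a complete Riemannian manifold of dimension $n\ge2$. If its geodesic flow is equicontinuous or recurrent with respect to the Sasaki metric, then $M$ is a compact P-manifold.
\end{ko}

\begin{proof}
If the flow is recurrent, then $\delta(T)<T$ for some $T>0$, so no geodesic segment of length $T$ is minimal.

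If the flow is equicontinuous, we argue as in \cite[\S6]{Pr}. The vectors $v$ and $-v$ are joined in their fibre by a path of length $\pi$. Dividing it into a fixed number of short pieces, we find a constant $C$ with $d(\gamma_v(t),\gamma_v(-t))\le C$ for all $v$ and $t$. So no segment of length greater than $C$ is minimal.

In both cases $M$ is compact, and theorem \ref{main} applies.
\end{proof}

Pries also asks whether a noncompact surface can have a geodesic flow which is only \emph{pointwise} equicontinuous for the Sasaki metric. Our method does not decide this.

\end{document}
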